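\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{\bf Multi-way spectral partitioning and \\ harmonic-mean Cheeger inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The higher-order Cheeger inequality controls the $k$-way expansion of a graph by one eigenvalue of its normalized Laplacian. In its sharp form, due to Li, it gives $k$ disjoint sets of expansion $O(\sqrt{\lambda_k\log k})$.

We prove an inequality that also uses the rest of the spectrum. Let $H$ be the harmonic mean of $\lambda_k,\ldots,\lambda_\ell$. Every graph has $k$ disjoint sets of expansion $O(\sqrt{\log k})\,H/\sqrt{\lambda_\ell}$, and the logarithm disappears once $\lambda_\ell$ exceeds an absolute constant multiple of $H$. The case $\ell=k$ is Li's theorem. Already for $k=2$, the result strengthens the improved Cheeger inequality of Kwok, Lau, Lee, Oveis Gharan and Trevisan.

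We also show that the harmonic mean is the correct quantity. For every prescribed spectrum, there is a graph with that spectrum, up to constant factors in the eigenvalues and in their positions above $k$, whose $k$-way expansion is $\Omega(\min_\ell H/\sqrt{\lambda_\ell})$. The proof of the upper bound contracts the graph along a spectral embedding and analyzes a random spanning forest of the result.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a weighted undirected graph on $n$ vertices whose normalized Laplacian has eigenvalues $0=\lambda_1\le\cdots\le\lambda_n\le2$. The \emph{expansion} $\phi(S)$ of a non-empty vertex set $S$ is the weight of the edges leaving $S$, divided by the total degree of $S$. The \emph{$k$-way expansion constant} is
$$
\rho_G(k)=\min_{S_1,\ldots,S_k}\ \max_i\ \phi(S_i),
$$
where $S_1,\ldots,S_k$ range over disjoint non-empty sets. Extending Cheeger's inequality \cite{AM85,Alo86}, Lee, Oveis Gharan and Trevisan \cite{LOT} proved that
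$$
\lambda_k/2\le\rho_G(k)\le O(k^2)\sqrt{\lambda_k}.
$$
They, and independently Louis, Raghavendra, Tetali and Vempala \cite{LRTV}, reduced the factor to $O(\sqrt{\log k})$ at the price of finding only $\Omega(k)$ sets. After polylogarithmic bounds for exactly $k$ sets, due to Li and to Lau (see the account in \cite{Li}), Li \cite[Theorem 1.1]{Li} showed that for every $G$ and $k$,
\begin{equation}\label{eq:li}
\rho_G(k)\le O\big(\sqrt{\lambda_k\log(k+1)}\big).
\end{equation}
No bound in terms of $k$ and $\lambda_k$ alone can do better in general.

Higher eigenvalues can help, however. Kwok, Lau, Lee, Oveis Gharan and Trevisan \cite{KLLOT} proved that for $\ell>k$,
\begin{equation}\label{eq:kllot}
\rho_G(2)\le O(\ell)\,\frac{\lambda_2}{\sqrt{\lambda_\ell}}
\qquad\text{and}\qquad
\rho_G(k)\le O(\ell k^6)\,\frac{\lambda_k}{\sqrt{\lambda_\ell}}.
\end{equation}
See \cite{KLL} for variants in which $\sqrt{\lambda_\ell}$ is replaced by a combinatorial parameter. These bounds ignore the eigenvalues between $\lambda_k$ and $\lambda_\ell$. We ask what the spectrum as a whole says about $\rho_G(k)$.

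\medskip\noindent
{\bf A harmonic-mean inequality.}
Assume that $\lambda_k>0$, since otherwise $\rho_G(k)=0$. For $k\le\ell\le n$, put
$$
H_{k,\ell}=\frac{\ell-k+1}{1/\lambda_k+1/\lambda_{k+1}+\cdots+1/\lambda_\ell}.
$$

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every graph $G$ and all $2\le k\le\ell\le n$,
\begin{equation}\label{eq:general}
\rho_G(k)\le C\sqrt{\log k}\ \frac{H_{k,\ell}}{\sqrt{\lambda_\ell}}.
\end{equation}
If $\lambda_\ell\ge C H_{k,\ell}$, then
\begin{equation}\label{eq:main}
\rho_G(k)\le C\,\frac{H_{k,\ell}}{\sqrt{\lambda_\ell}}.
\end{equation}
\end{theorem}

The new content is \eqref{eq:main}, whose proof does not use \eqref{eq:li} or \eqref{eq:kllot}. We use \eqref{eq:li} only to obtain \eqref{eq:general} in the remaining range $\lambda_\ell<CH_{k,\ell}$.

Taking $\ell=k$ in \eqref{eq:general} gives back \eqref{eq:li}, and $H_{k,\ell}\le(\ell-k+1)\lambda_k$ gives both parts of \eqref{eq:kllot}. The harmonic mean is often far smaller than this. For every $a$ with $k\le a\le\ell$,
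\begin{equation}\label{eq:three}
H_{k,\ell}\le\frac{\ell-k+1}{a-k+1}\,\lambda_a.
\end{equation}
So if half of $\lambda_k,\ldots,\lambda_\ell$ are $O(\lambda_k)$, the factor $\ell$ in \eqref{eq:kllot} disappears altogether. Even the best choice of $a$ in \eqref{eq:three} can lose an unbounded factor. If $\lambda_{k+i}=(i+1)\e$ for $0\le i<J$ and $\lambda_{k+J}=1$, then $H_{k,k+J}\asymp\e J/\log J$, while the right-hand side of \eqref{eq:three} is at least $\e J$.

\medskip\noindent
{\bf Gaps in the spectrum.}
It is shown in \cite{LOT} that $\rho_G(k)\le O(\sqrt{\lambda_{2k}})$ when $\lambda_{4k}\ge\Omega(\log^2k)\,\lambda_{2k}$. Since $H_{k,4k}\le3\lambda_{2k}$, we can weaken the hypothesis and strengthen the conclusion.

\begin{corollary}
If $\lambda_{4k}\ge3C\lambda_{2k}$, then $\rho_G(k)\le3C\,\lambda_{2k}/\sqrt{\lambda_{4k}}$.
\end{corollary}

\noindent
{\bf Optimality for every spectrum.}
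Define
$$
\Theta_G(k)=\min_{k\le\ell\le n}\frac{H_{k,\ell}}{\sqrt{\lambda_\ell}}\ \le\ \sqrt{\lambda_k}.
$$
If $\Theta_G(k)\le\sqrt{\lambda_k}/C$, then the minimizing $\ell$ has $H_{k,\ell}\le\sqrt{\lambda_k\lambda_\ell}/C\le\lambda_\ell/C$. Thus the hypothesis of \eqref{eq:main} is automatic whenever the higher eigenvalues gain more than a constant factor.

\begin{corollary}\label{cor:theta}
If $\Theta_G(k)\le\sqrt{\lambda_k}/C$, then $\rho_G(k)\le C\,\Theta_G(k)$.
\end{corollary}

This bound has a matching example for each spectrum, and not just for a worst one.

\begin{theorem}\label{thm:lower}
Let $k\ge2$ and $0<\xi_0\le\xi_1\le\cdots\le\xi_J\le1$, and put
$$
\Theta=\min_{0\le i\le J}\ \frac{i+1}{\sqrt{\xi_i}\,\sum_{j=0}^i1/\xi_j}.
$$
There is a graph $G$ with $\rho_G(k)\ge\Theta/5$ such that $\lambda_{k+i}\le2\xi_i$ and $\lambda_{k+2i}\ge\xi_i/10$ for all $0\le i\le J$.
\end{theorem}

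So no spectral bound that is stable under constant-factor changes in the eigenvalues $\lambda_{k+i}$ and in the offsets $i$ can improve on $\Theta_G(k)$ by more than a constant factor. The factor $\sqrt{\log k}$ in \eqref{eq:general} is also needed, for every pair $k\le\ell$; see Section \ref{sec:examples}.

\subsection{Partitioning with random forests}

We outline the proof of \eqref{eq:main}. Passing to a resolvent of the Laplacian reduces it to the following statement. If $N$ eigenvalues lie below $1/2$, and $\tau<\rho_G(k)$ is at most a small constant, then
\begin{equation}\label{eq:goal}
\tau\sum_{a=k}^N\frac1{\lambda_a}\le O(N-k+1).
\end{equation}
Rounding one eigenvalue scale at a time would lose a factor equal to the number of scales, so we treat all scales together.

\medskip\noindent
{\bf Where the harmonic mean comes from.}
For a connected graph, $\sum_{a\ge2}1/\lambda_a$ is Kemeny's constant. It is a weighted count of spanning forests with two components \cite{CZ}, and each such forest defines a cut. Adding an edge of that cut produces a spanning tree, and every spanning tree arises in $n-1$ ways \cite{KKW}. Together these two facts give $\rho_G(2)\sum_{a\ge2}1/\lambda_a\le n-1$. To reach \eqref{eq:goal}, we must replace $n$ by a count of small eigenvalues, and then handle exactly $k$ sets.

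\medskip\noindent
{\bf Quantizing the embedding.}
We embed the graph by functions of the form $f_a/\lambda_a$, where $f_a$ has Rayleigh quotient at most $\lambda_a$, and contract it to few cells. This is a vector-valued analogue of the step-function approximation in \cite{KLLOT}. Where the embedding is locally high-dimensional, contraction increases its energy. But such regions carry many more small eigenvalues than cells, and we use this surplus to give their cells large weights. The forest argument tolerates these weights (Section \ref{sec:quant}).

\medskip\noindent
{\bf Exactly $k$ sets.}
We choose a family of disjoint non-expanding sets that maximizes a simple potential. Its better members, the \emph{cores}, expand internally, and few non-expanding sets fit outside them. We work only with functions that have mean zero on every core. Each core accounts for a small eigenvalue, and this is what turns $N$ into $N-k+1$ (Section \ref{sec:cores}).

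\section{Preliminaries}

Let $V$ be a finite set with symmetric weights $w(u,v)\ge0$. Loops are allowed, and the degrees $\mu(v)=\sum_uw(u,v)$ are assumed positive. Sums of $\mu$ and $w$ over sets are written $\mu(S)$ and $w(S,T)$. We put $\overline S=V\setminus S$ and $\partial S=w(S,\overline S)$, so that $\phi(S)=\partial S/\mu(S)$. The notation $x\lesssim y$ means that $x\le cy$ for an absolute constant $c$, and $x_+=\max(x,0)$.

\subsection{The weighted Laplacian}

For a map $f$ from $V$ to a Euclidean space, define
$$
\|f\|^2=\sum_v\mu(v)|f(v)|^2,\qquad
\En(f)=\sum_{\{u,v\}}w(u,v)\,|f(u)-f(v)|^2 .
$$
Then $\En(f)\le2\|f\|^2$ and $\En(\1_S)=\partial S$. Real functions form a Hilbert space $\ell^2(\mu)$ with inner product $\langle\cdot,\cdot\rangle$. For Euclidean vectors we write $x\cdot y$. The operator
$$
Lf(v)=\frac1{\mu(v)}\sum_uw(u,v)(f(v)-f(u))
$$
is self-adjoint on $\ell^2(\mu)$, satisfies $\langle f,Lf\rangle=\En(f)$, and has eigenvalues $\lambda_1,\ldots,\lambda_n$. The \emph{Rayleigh quotient} of $f$ is $\En(f)/\|f\|^2$.

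We use two standard consequences of the min-max principle. The first is interlacing: the $j$th eigenvalue of $\En$ on a subspace of codimension $m$ lies in $[\lambda_j,\lambda_{j+m}]$. The second follows from the inequality $\En(\sum f_i)\le2\sum\En(f_i)$ for disjointly supported functions.

\begin{lemma}\label{lem:disjoint}
Let $E_1,E_2,\ldots$ be subspaces of $\ell^2(\mu)$ supported on pairwise disjoint sets, with total dimension $d$. If every non-zero member of every $E_i$ has Rayleigh quotient at most $c$, then $\lambda_d\le2c$.
\end{lemma}

\subsection{Random spanning forests}

A \emph{weighted partition} is a partition of $V$ into \emph{cells} $Y$, each with a weight $\omega(Y)\ge1$. It has a distinguished \emph{ground cell} $Y_0$, which may be empty and has weight $1$. Its \emph{size} is $\sum_{Y\ne Y_0}\omega(Y)$. Let $\omega(v)$ be the weight of the cell containing $v$. A map $f$ is \emph{adapted} if it is constant on cells and vanishes on $Y_0$. For such $f$, we put
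$$
\tilde\En(f)=\sum_{\{u,v\}}\frac{w(u,v)}{\min(\omega(u),\omega(v))}\,|f(u)-f(v)|^2 .
$$
The next lemma uses the random forest studied in \cite{AG} and the edge-adding argument of \cite{KKW}.

\begin{lemma}\label{lem:forest}
Given a weighted partition of size $\Omega$ and a number $q>0$, there is a random family $\mathcal T$ of disjoint non-empty subsets of $V$ such that:
\begin{enumerate}
\item[(i)] $\E\sum_{T\in\mathcal T}\phi(T)\le q\,\Omega$.
\item[(ii)] For every $h\in\ell^2(\mu)$ and every adapted real function $f$,
$$
\E\sum_{T\in\mathcal T}\frac{\langle h,\1_T\rangle^2}{\mu(T)}\ \ge\ q\left(2\langle h,f\rangle-\tilde\En(f)-q\|f\|^2\right).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Form the graph whose nodes are the cells. An edge $e=\{Y,Y'\}$ has the two weights $w_e=w(Y,Y')$ and $\tilde w_e=w_e/\min(\omega(Y),\omega(Y'))$. For a spanning forest $\mathcal F$ of this graph, let $\mathcal T$ consist of the components not containing $Y_0$, viewed as subsets of $V$. Choose $\mathcal F$ with probability proportional to
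$$
\prod_{e\in\mathcal F}\tilde w_e\prod_{T\in\mathcal T}q\mu(T).
$$

If $e$ joins distinct components $T,T'$ of $\mathcal F$, then
$$
\pr(\mathcal F)\,\tilde w_e\left(\frac1{\mu(T)}+\frac1{\mu(T')}\right)=q\,\pr(\mathcal F+e),
$$
where $1/\mu$ is read as $0$ for the component of $Y_0$. Multiplying by $w_e/\tilde w_e$ and summing over $\mathcal F$ and $e$ gives $\E\sum_T\phi(T)=q\,\E\sum_{e\in\mathcal F}w_e/\tilde w_e$. Root every component, using $Y_0$ as the root of its own. Then $w_e/\tilde w_e$ is at most the weight of the child endpoint of $e$. These endpoints are distinct and differ from $Y_0$, which proves (i).

Next, join each $Y\ne Y_0$ to $Y_0$ by an extra edge of weight $q\mu(Y)$. Let $\mathsf M$ be the resulting Laplacian matrix with the row and column of $Y_0$ deleted. It is the matrix of the form $\tilde\En(f)+q\|f\|^2$ on adapted functions. By the all-minors matrix-tree theorem \cite{Cha}, $\det\mathsf M$ is the total weight of the spanning trees of this graph. Its $(Y,Y')$ cofactor is the total weight of the two-component spanning forests in which $Y$ and $Y'$ both lie in the component avoiding $Y_0$. Summing out the extra edges yields
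$$
\mathsf M^{-1}(Y,Y')=\E\sum_{T\in\mathcal T}\frac{\1[Y\cup Y'\subseteq T]}{q\mu(T)}.
$$
Now (ii) follows from $x^{\top}\mathsf M^{-1}x\ge2x^\top f-f^\top\mathsf Mf$, with $x(Y)=\langle h,\1_Y\rangle$.
\end{proof}

\section{Cores}\label{sec:cores}

Throughout this section, $N$ is the number of eigenvalues smaller than $1/2$. We fix $k\le N$, a number $0<\tau\le1/60$ with $\tau<\rho_G(k)$, and a parameter $\gamma\in(0,1)$. Implicit constants do not depend on $\gamma$.

\subsection{An extremal family}

Among all families $\mathcal S$ of disjoint non-empty sets, choose one that maximizes
$$
\sum_{S\in\mathcal S}\left(1-\frac{\phi(S)}\tau\right).
$$
Every member has $\phi(S)\le\tau$, so $|\mathcal S|\le k-1$. The members with $\phi(S)\le(1-\gamma)\tau$ are the \emph{cores}, and we call them $S_1,\ldots,S_m$. Put
$$
D=k-m\ge1,\qquad U=V\setminus\bigcup_iS_i,\qquad W=\{f:\langle f,\1_{S_i}\rangle=0\text{ for all }i\}.
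$$
Boundary inequalities like part (i) below are central in the work of Lau and Li; see \cite[Section 3]{Li}. A related local search appears in \cite{OT}.

\begin{lemma}\label{lem:cores}
Let $S$ be a core and $T\subseteq S$.
\begin{enumerate}
\item[(i)] $w(T,\overline S)\le\phi(S)\mu(T)+w(T,S\setminus T)$.
\item[(ii)] $w(T,S\setminus T)\ge\frac{\gamma\tau}4\min\{\mu(T),\mu(S\setminus T)\}$.
\end{enumerate}
Moreover, $U$ contains at most $2\gamma D$ disjoint non-empty sets of expansion at most $\tau/2$.
\end{lemma}

\begin{proof}
We may assume that $T$ and $T'=S\setminus T$ are non-empty. Put $e=w(T,T')$. Replacing $S$ by $T'$ cannot increase the objective, so
$$
\partial S-w(T,\overline S)+e=\partial T'\ge\phi(S)(\mu(S)-\mu(T)).
$$
This is (i). It implies $\phi(T)\le\phi(S)+2e/\mu(T)$, and likewise for $T'$. Replacing $S$ by the two sets $T,T'$ shows that $\phi(T)+\phi(T')\ge\tau+\phi(S)$. Hence $4e/\min\{\mu(T),\mu(T')\}\ge\tau-\phi(S)\ge\gamma\tau$, which is (ii).

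Finally, the members of $\mathcal S$ that are not cores contribute at most $\gamma D$ in total. We could replace them by any disjoint subsets of $U$, and a set of expansion at most $\tau/2$ contributes at least $1/2$.
\end{proof}

\subsection{Routing to the cores}

We now build an operator that fixes $W$ and nearly annihilates the indicators of most non-expanding sets.

\begin{lemma}\label{lem:A}
There is a linear operator $A$ on $\ell^2(\mu)$, of norm at most $4$, such that $Af=f$ for $f\in W$, and every family $\mathcal T$ of disjoint non-empty sets satisfies
$$
\sum_{T\in\mathcal T}\frac{\|A\1_T\|^2}{\mu(T)}\le4\gamma D+\frac{64}{\gamma\tau}\sum_{T\in\mathcal T}\phi(T).
$$
\end{lemma}

\begin{proof}
Let $\alpha=\tau/4$. As in \cite[Section 3]{Li}, choose a possibly empty set $U_1\subseteq U$ minimizing $\partial U_1-\alpha\mu(U_1)$. Put $U_0=U\setminus U_1$. Comparing $U_1$ with $U_1\setminus T$ gives
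\begin{equation}\label{eq:stable}
w(T,\overline{U_1})\le\alpha\mu(T)+w(T,U_1\setminus T)\qquad(T\subseteq U_1).
\end{equation}
Comparing it with $U_1\cup T$ gives $\partial T\ge\alpha\mu(T)$ for all $T\subseteq U_0$. By the max-flow min-cut theorem, each $v\in U_0$ can therefore send $\alpha\mu(v)$ units of flow out of $U_0$, simultaneously and within the capacities $w$. Decompose this flow into paths that stop on first leaving $U_0$. Let $\pi(v,x)$ be the amount sent from $v$ to $x\notin U_0$. Then
\begin{equation}\label{eq:flow}
\sum_v\pi(v,x)\le w(x,U_0),\qquad\sum_{v,x}\pi(v,x)\,|\1_T(v)-\1_T(x)|\le\partial T\quad(T\subseteq V).
\end{equation}

Given $f$, define $\bar f$ as follows. On each core it equals the $\mu$-mean of $f$ over that core. On $U_1$ it is zero. For $v\in U_0$,
$$
\bar f(v)=\frac1{\alpha\mu(v)}\sum_x\pi(v,x)\bar f(x).
$$
Put $Af=f-\bar f$. Clearly $A$ fixes $W$. Jensen's inequality, \eqref{eq:flow} and $\partial S_i\le4\alpha\mu(S_i)$ give $\|\bar f\|^2\le5\|f\|^2$. Hence $\|A\|\le4$.

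Now let $f=\1_T$, and write $\nu(x)=\mu(x)+w(x,U_0)/\alpha$. Since $|Af|\le1$, it follows from \eqref{eq:flow} that
$$
\|Af\|^2\le\sum_v\mu(v)|Af(v)|\le\frac{\partial T}\alpha+\sum_{x\notin U_0}\nu(x)|Af(x)|.
$$
By \eqref{eq:stable}, the vertices of $U_1$ contribute at most $2\mu(T\cap U_1)+w(T\cap U_1,U_1\setminus T)/\alpha$ to the last sum.

For a core $S$, let $T'$ be whichever of $S\cap T$ and $S\setminus T$ has smaller measure, and let $e=w(T',S\setminus T')$. On $S\setminus T'$ we have $|Af|=\mu(T')/\mu(S)$. So by Lemma \ref{lem:cores}, the contribution of $S$ is at most
$$
\nu(T')+\frac{\mu(T')}{\mu(S)}\,\nu(S)\le10\mu(T')+\frac e\alpha\le\frac{11e}{\gamma\alpha}.
$$
The edges counted for $U_1$ and for the different cores are distinct edges leaving $T$. Therefore
$$
\|A\1_T\|^2\le2\mu(T\cap U_1)+\frac{12}{\gamma\alpha}\,\partial T.
$$

Call $T$ \emph{exceptional} if $\mu(T\cap U_1)>2\,\partial T/\alpha$. In that case \eqref{eq:stable} gives
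$$
\partial(T\cap U_1)\le\alpha\mu(T\cap U_1)+2\,\partial T\le\frac\tau2\,\mu(T\cap U_1).
$$
By Lemma \ref{lem:cores}, $\mathcal T$ has at most $2\gamma D$ exceptional members. Bound $\mu(T\cap U_1)$ by $\mu(T)$ for these, and by $2\,\partial T/\alpha$ for the others. The lemma follows.
\end{proof}

\subsection{Discounting the eigenvalues of the cores}

Put
$$
M=N-m=(N-k+1)+(D-1).
$$

\begin{lemma}\label{lem:rigid}
There are a set $R\subseteq V$ and an orthogonal projection $P$ on $\ell^2(\mu)$, of rank at most $2M$, such that
\begin{align}
\|g\|^2&\le\|Pg\|^2+4\,\En(g)&&\text{for all $g$ vanishing on $R$},\label{eq:poincare}\\
\|f\1_R\|^2+\En(f\1_{\overline R})&\lesssim\En(f)&&\text{for all $f\in W$}.\label{eq:cutoff}
\end{align}
\end{lemma}

\begin{proof}
Call a core $S$ \emph{rigid} if $\En(g)\ge\|g\|^2/30$ for every $g$ supported on a subset of $S$ of measure at most $\mu(S)/2$. Let $R$ be the union of the rigid cores, and let $m'$ be the number of other cores.

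Suppose that $g$ witnesses that $S$ is not rigid. Then $\langle g,\1_S\rangle^2\le\frac12\|g\|^2\|\1_S\|^2$. So on the two-dimensional span of $g$ and $\1_S$, the Rayleigh quotient is at most $\frac2{30}(1-2^{-1/2})^{-1}<\frac14$. Applying Lemma \ref{lem:disjoint} to these spans and to the indicators of the rigid cores gives $m+m'\le N$. That is, $m'\le M$.

Consider $\En$ on the space of functions vanishing on $R$. Let $P$ project onto the span of its eigenfunctions with eigenvalue below $1/4$. Then \eqref{eq:poincare} holds. Applying Lemma \ref{lem:disjoint} to the range of $P$ and the indicators of the rigid cores gives $\operatorname{rank}P\le N-(m-m')\le2M$.

For \eqref{eq:cutoff}, let $S$ be rigid, and let $\En_S$ be the part of $\En$ coming from edges inside $S$. Let $t$ be a $\mu$-median of $f$ on $S$, and let $g$ be either $(f-t)_+\1_S$ or $(t-f)_+\1_S$. Integrating Lemma \ref{lem:cores}(i) over the level sets of $g^2$ and using Cauchy--Schwarz,
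$$
\sum_{v\in S}w(v,\overline S)g(v)^2\le\tau\|g\|^2+\sum_{\{u,v\}\subseteq S}w(u,v)|g(u)^2-g(v)^2|\le\tau\|g\|^2+\sqrt{2\En_S(g)}\,\|g\|.
$$
Rigidity and $\tau\le1/60$ now give $\frac1{60}\|g\|^2\le\En_S(g)+\sqrt{2\En_S(g)}\,\|g\|$. Hence $\|g\|^2\lesssim\En_S(g)\le\En_S(f)$. As $f$ has mean zero on $S$, we obtain $\|f\1_S\|^2\le\|(f-t)\1_S\|^2\lesssim\En_S(f)$. Summing over rigid cores gives $\|f\1_R\|^2\lesssim\En(f)$. Finally, $\En(f\1_{\overline R})\le2\En(f)+4\|f\1_R\|^2$.
\end{proof}

\section{Quantizing an embedding}\label{sec:quant}

This section uses only that $M\ge1$, that $P$ has rank at most $2M$, and that \eqref{eq:poincare} holds. For a map $F:V\to\R^d$ and a set $I$ of coordinates, let $F_I$ be the projection of $F$ to those coordinates.

\begin{theorem}\label{thm:quant}
Let $F:V\to\R^d$ vanish on $R$. There are a weighted partition of size $O(M)$ and an adapted map $\tilde F:V\to\R^d$ with the following properties.
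\begin{enumerate}
\item[(i)] $\tilde\En(\tilde F)\lesssim\En(F)$.
\item[(ii)] If $I$ and $\beta\ge2$ satisfy $\|x\cdot F_I\|\le\beta|x|$ for all $x\in\R^I$, then
$$
\|\tilde F_I-F_I\|^2\lesssim\En(F)\log\beta+M.
$$
\end{enumerate}
\end{theorem}

\subsection{The local resolution}

Let $P(u,v)=\sum_je_j(u)e_j(v)$, where $\{e_j\}$ is an orthonormal basis of the range of $P$. Define a measure on $\R^d$ by
$$
\sigma=\delta_0+\sum_v\mu(v)P(v,v)\,\delta_{F(v)}.
$$
Its total mass is at most $3M$. Let $B(x,t)$ denote the closed Euclidean ball, and put
$$
r(x)=\min\{t\ge0:\sigma(B(x,t))\ge1/4\},\qquad r_v=r(F(v)).
$$
The function $r$ is $1$-Lipschitz and $r(0)=0$. The open ball of radius $r(x)$ about $x$ has $\sigma$-measure less than $1/4$.

Since $|P(u,v)|^2\le P(u,u)P(v,v)$, every $\psi:V\to\R$ and every symmetric relation $\approx$ on $V$ satisfy
\begin{equation}\label{eq:schur}
\sum_{u\approx v}\mu(u)\mu(v)\,|P(u,v)\psi(u)\psi(v)|\le\sum_u\mu(u)\psi(u)^2\,\sigma(\{F(v):v\approx u\}).
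\end{equation}
Here and below, double sums are over ordered pairs. For a vector-valued map $\Phi$ on $V$, write
$$
\Sigma(\Phi)=\sum_{u,v}\mu(u)\mu(v)\,|P(u,v)|\,|\Phi(u)\cdot\Phi(v)|.
$$

\begin{lemma}\label{lem:key}
Suppose that $|\Phi(v)|\le r_v$ and $|\Phi(u)-\Phi(v)|\le\Lambda|F(u)-F(v)|$ for all $u,v$. Then for every $p\ge1$,
$$
\|\Phi\|^2\le22\,(\Lambda^2+p)\,\En(F)+2^{1-p}\,\Sigma(\Phi).
$$
\end{lemma}

\begin{proof}
Write $\delta=|F(u)-F(v)|$. On the vertices with $r_v>0$, consider
$$
K(u,v)=\left(\frac{2r_ur_v}{r_u^2+r_v^2+\delta^2}\right)^{2p}.
$$
This is a negative power of the hyperbolic cosine of a hyperbolic distance; compare \cite{FH}. It is positive semi-definite, because the Gaussian kernel is, and
$$
(r_u^2+r_v^2+\delta^2)^{-2p}=\frac1{\Gamma(2p)}\int_0^\infty t^{2p-1}e^{-tr_u^2}e^{-tr_v^2}e^{-t\delta^2}\,dt.
$$
So $K(u,v)=\kappa_u\cdot\kappa_v$ for some unit vectors $\kappa_v$. Put $\Psi(v)=\Phi(v)\otimes\kappa_v$, with $\Psi(v)=0$ if $r_v=0$.

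Since $|r_u-r_v|\le\delta$, we have $K(u,v)\ge(1+\delta^2/(r_ur_v))^{-2p}\ge1-2p\delta^2/(r_ur_v)$. Therefore
$$
|\Psi(u)-\Psi(v)|^2=|\Phi(u)-\Phi(v)|^2+2\,\Phi(u)\cdot\Phi(v)\,(1-K(u,v))\le(\Lambda^2+4p)\,\delta^2 .
$$
The final bound also holds if $r_ur_v=0$. The map $\Psi$ vanishes on $R$, so applying \eqref{eq:poincare} to each coordinate gives
$$
\|\Phi\|^2=\|\Psi\|^2\le\sum_{u,v}\mu(u)\mu(v)P(u,v)K(u,v)\,\Phi(u)\cdot\Phi(v)+4(\Lambda^2+4p)\,\En(F).
$$
By \eqref{eq:schur}, the pairs with $\delta<\min(r_u,r_v)$ contribute at most $\frac14\|\Phi\|^2$. Every other pair has $r_u^2+r_v^2+\delta^2\ge2\sqrt2\,r_ur_v$, and hence $K(u,v)\le2^{-p}$. Rearranging completes the proof.
\end{proof}

\subsection{Classes of vertices}

We first select centers by a greedy rule, as in facility location \cite{MP}. Scan the points of $\{0\}\cup F(V)$ in order of non-decreasing $r$, starting with $0$. Keep a point $x$ if $B(x,r(x))$ is disjoint from the balls of the points kept earlier. The set $Z$ of kept points has $|Z|\le12M$, and each vertex $v$ has a center $z(v)\in Z$ with
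\begin{equation}\label{eq:center}
|F(v)-z(v)|\le2r_v.
\end{equation}

Below, $s$ ranges over the integer powers of $2$. Let $V_s=\{v:s\le r_v<2s\}$. Put $Z_s=Z$ for all sufficiently small $s$, and let $Z_{2s}$ be a maximal subset of $Z_s$ with pairwise distances at least $2s$. Every point of $Z$ is within $2s$ of $Z_s$. So $F(v)$ is within $6s$ of $Z_s$ for every $v\in V_s$. Define the measures
$$
\sigma_s=\sigma\big|_{\{x\,:\,s/2<r(x)<4s\}}+\sum_{z\in Z_s\setminus Z_{64s}}\delta_z.
$$
A point is counted at no more than three scales in the first term, and six in the second. Hence
\begin{equation}\label{eq:budget}
\sum_s\sigma_s(\R^d)\lesssim M.
\end{equation}
The \emph{class} of a vertex $v\in V_s$ is the least integer $i\ge0$ with
$$
\sigma_s\big(B(F(v),30s)\big)\le16^i.
$$
This ball contains at most one point of $Z_{64s}$, and so at most $16^i+1$ points of $Z_s$. Vertices with $r_v=0$ have class $0$.

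\begin{lemma}\label{lem:class}
For each $i\ge0$, the vertices $v$ of class $i$ satisfy $\sum\mu(v)\,r_v^2\lesssim4^i\,\En(F)$.
\end{lemma}

\begin{proof}
Fix a scale $s$. Let $Z'$ consist of the points of $Z_s$ within $6s$ of $F(v)$ for some $v\in V_s$ of class $i$. For $x\in\R^d$, define $b(x),\theta(x)\in\R^{Z'}$ by
$$
b_z(x)=(7s-|x-z|)_+,\qquad\theta_z(x)=\left(\frac{b_z(x)}{\max\{|b(x)|_4,\,s\}}\right)^2,
$$
where $|\cdot|_4$ is the $\ell_4$ norm. Then $|\theta|\le1$, with equality at $F(v)$ for each $v\in V_s$ of class $i$.

If $b(x)\ne0$, then $x$ is within $13s$ of $F(v)$ for such a vertex $v$. The ball $B(F(v),30s)$ then contains every $z$ with $b_z(x)\ne0$, and every $x'$ with $\theta(x)\cdot\theta(x')\ne0$. In particular $b(x)$ has at most $16^i+1$ non-zero coordinates, so $b$ is $O(2^i)$-Lipschitz into $\ell_4$. The map $b\mapsto b/\max\{|b|_4,s\}$ is $(2/s)$-Lipschitz. Squaring coordinates is $2$-Lipschitz from the unit ball of $\ell_4$ to $\ell_2$. Thus $\theta$ is $O(2^i/s)$-Lipschitz.

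Now set
$$
\Phi_s(v)=\big(\min\{r_v-s/2,\ s/2,\ 4s-r_v\}\big)_+\ \theta(F(v)),\qquad\Phi=\bigoplus_s\Phi_s.
$$
Each vertex has at most three non-zero components $\Phi_s(v)$, each of length at most $r_v/2$. So $\Phi$ satisfies the hypotheses of Lemma \ref{lem:key} with $\Lambda\lesssim2^i$. Also $|\Phi(v)|\ge r_v/4$ for every $v$ of class $i$.

For fixed $u$, the points $F(v)$ with $\Phi_s(u)\cdot\Phi_s(v)\ne0$ have $s/2<r_v<4s$, and they lie in a single ball of $\sigma_s$-measure at most $16^i$. By \eqref{eq:schur},
$$
\Sigma(\Phi)\le\sum_s\Sigma(\Phi_s)\le16^i\,\|\Phi\|^2 .
$$
Lemma \ref{lem:key} with $p=4i+2$ now yields $\|\Phi\|^2\lesssim4^i\,\En(F)$.
\end{proof}

\subsection{The cells}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Group the vertices of class $0$ according to their centers $z(v)$. These cells have weight $1$, and on them we put $\tilde F(v)=z(v)$. The ground cell is the one with center $0$.

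For each $i\ge1$ and each $s$, choose a maximal set of class-$i$ vertices of $V_s$ whose images are at pairwise distances greater than $60s$. Assign every class-$i$ vertex of $V_s$ to a chosen vertex whose image is within $60s$ of its own. The resulting cells have weight $8^i$. On each of them, $\tilde F$ is the $\mu$-mean of $F$ over the cell.

The balls of radius $30s$ about the chosen images are disjoint, and each has $\sigma_s$-measure more than $16^{i-1}$. By \eqref{eq:budget} there are $O(16^{-i}M)$ cells of class $i$. So the size of the partition is at most $|Z|+O(M)\sum_i2^{-i}\lesssim M$.

\medskip\noindent
{\bf Property (i).} By construction, $|\tilde F(v)-F(v)|\le120\,r_v$ for all $v$. As $r$ is $1$-Lipschitz,
$$
|\tilde F(u)-\tilde F(v)|\lesssim\min(r_u,r_v)+|F(u)-F(v)|.
$$
Together with Lemma \ref{lem:class}, this gives
$$
\tilde\En(\tilde F)\lesssim\En(F)+\sum_v\frac{\mu(v)\,r_v^2}{\omega(v)}\lesssim\En(F)+\sum_{i\ge0}\frac{4^i}{8^i}\,\En(F)\lesssim\En(F).
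$$

\noindent
{\bf Property (ii).} By \eqref{eq:center} and Lemma \ref{lem:class}, class $0$ contributes $O(\En(F))$. For the other classes, let $\Phi(v)$ be the nearest point to $F_I(v)$ in the ball of radius $r_v$ about the origin. Then $|\Phi(v)|=\min\{r_v,|F_I(v)|\}$, and $\Phi$ satisfies the hypotheses of Lemma \ref{lem:key} with $\Lambda=2$.

If $u,v$ share a cell of positive class at scale $s$, then
$$
|F_I(u)-F_I(v)|\le\min\{120s,\ |F_I(u)|+|F_I(v)|\}\le120\,(|\Phi(u)|+|\Phi(v)|).
$$
A variance is half the mean squared distance between two independent samples. So these cells contribute $O(\|\Phi\|^2)$ in total.

It remains to bound $\|\Phi\|^2$. We have $\sum_{u,v}\mu(u)\mu(v)P(u,v)^2=\operatorname{rank}P\le2M$, and
$$
\sum_v\mu(v)\,(\Phi(u)\cdot\Phi(v))^2\le\|\Phi(u)\cdot F_I\|^2\le\beta^2|\Phi(u)|^2
$$
for each fixed $u$. By Cauchy--Schwarz, $\Sigma(\Phi)\le\beta\sqrt{2M}\,\|\Phi\|$. Lemma \ref{lem:key} with $p=\log_2\beta$ gives
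$$
\|\Phi\|^2\lesssim\En(F)\log\beta+\sqrt M\,\|\Phi\|.
$$
Hence $\|\Phi\|^2\lesssim\En(F)\log\beta+M$.
\end{proof}

\section{Harmonic-mean Cheeger inequalities}

\subsection{The inequality at unit scale}

\begin{theorem}\label{thm:unit}
There is an absolute constant $C_0\ge1$ with the following property. Suppose that $G$ has exactly $N$ eigenvalues smaller than $1/2$. If $k\le N$, $0<\tau\le1/60$ and $\tau<\rho_G(k)$, then
$$
\tau\sum_{a=k}^N\frac1{\lambda_a}\le C_0\,(N-k+1).
$$
\end{theorem}

\begin{proof}
We use the notation of Section \ref{sec:cores}. The absolute constants $\e\in(0,1/2)$ and $\gamma$ will be chosen below, in that order. Put $q=\lambda_k$, which is positive because $\rho_G(k)>0$.

An eigenvalue larger than $\e$ contributes at most $1/\e$ to the left-hand side. So we may assume that $q\le\e$, and it suffices to bound the sum up to $N'$, the number of eigenvalues that are at most $\e$.

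By interlacing, there are orthonormal functions $f_1,\ldots,f_d\in W$, where $d=N'-m$, such that
$$
\En(f_j)\le\xi_j,\qquad\text{where }\xi_j=\max\{\lambda_{m+j},\,q\}.
$$
Put
\begin{equation}\label{eq:X}
X=\sum_{j=1}^d\frac1{\xi_j}=\frac{D-1}q+\sum_{a=k}^{N'}\frac1{\lambda_a}\ \ge\ \frac Dq.
\end{equation}
We claim that for an absolute constant $C_2\ge1$,
\begin{equation}\label{eq:claim}
\tau X\le C_2M=C_2(N-k+1)+C_2(D-1).
\end{equation}
This implies the theorem. If $\tau/q\ge C_2$, the terms involving $D-1$ cancel. If $\tau/q<C_2$, then every term $\tau/\lambda_a$ is at most $C_2$. In proving \eqref{eq:claim}, we may assume that $M\le X$.

\medskip\noindent
{\bf The embedding.}
Let $F^*=(f_1/\xi_1,\ldots,f_d/\xi_d)$ and $F=F^*\1_{\overline R}$. By \eqref{eq:cutoff},
$$
\En(F)+\|F-F^*\|^2\lesssim\En(F^*)\le X.
$$
Also $q\|F^*\|^2\le X$. Apply Theorem \ref{thm:quant} to $F$, obtaining a weighted partition and a map $\tilde F$.

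For $t\in\{\e,\e/2,\e/4,\ldots\}$, let $I_t=\{j:t/2<\xi_j\le t\}$. Then $|I_t|\le tX$, and $I_t$ is empty unless $t\ge q$. Because the $f_j$ are orthonormal, part (ii) of Theorem \ref{thm:quant} applies to $I_t$ with $\beta=2/t$. It gives
\begin{equation}\label{eq:block}
\|\tilde F_{I_t}-F^*_{I_t}\|^2\lesssim X\log(2/t).
\end{equation}

We draw two conclusions from this. First, $A$ fixes each $F_j^*$ and has norm at most $4$. So by Cauchy--Schwarz within each block,
\begin{equation}\label{eq:corr}
\sum_j\langle f_j,A\tilde F_j\rangle\ge X-4\sum_t\sqrt{|I_t|}\ \|\tilde F_{I_t}-F^*_{I_t}\|\ge X-O(X)\sum_t\sqrt{t\log(2/t)}\ge\frac X2,
\end{equation}
once $\e$ is a small enough absolute constant. Second, \eqref{eq:block} gives $q\|\tilde F-F^*\|^2\lesssim X\sum_tt\log(2/t)\lesssim X$. With part (i) of Theorem \ref{thm:quant}, we get
\begin{equation}\label{eq:energy}
\tilde\En(\tilde F)+q\|\tilde F\|^2\le C_1X.
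\end{equation}
Neither $\e$ nor the constant $C_1\ge1$ depends on $\gamma$.

\medskip\noindent
{\bf The forest.}
Let $\mathcal T$ be the random family that Lemma \ref{lem:forest} provides for this partition and this $q$. Apply part (ii) of that lemma with $h=A^*f_j$, where $A^*$ is the adjoint of $A$, and $f=\tilde F_j/(2C_1)$. Sum over $j$. Bessel's inequality, \eqref{eq:corr} and \eqref{eq:energy} give
$$
\E\sum_{T\in\mathcal T}\frac{\|A\1_T\|^2}{\mu(T)}\ge\sum_j\E\sum_{T\in\mathcal T}\frac{\langle A^*f_j,\1_T\rangle^2}{\mu(T)}\ge q\left(\frac X{2C_1}-\frac X{4C_1}\right)=\frac{qX}{4C_1}.
$$
On the other hand, Lemma \ref{lem:A}, Lemma \ref{lem:forest}(i) and \eqref{eq:X} give
$$
\E\sum_{T\in\mathcal T}\frac{\|A\1_T\|^2}{\mu(T)}\le4\gamma D+\frac{O(qM)}{\gamma\tau}\le4\gamma\,qX+\frac{O(qM)}{\gamma\tau}.
$$
Choosing $\gamma=1/(32C_1)$ proves \eqref{eq:claim}.
\end{proof}

\subsection{Changing the scale}

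For $0<y\le2$, let $Q=y(y+L)^{-1}$. This operator is self-adjoint on $\ell^2(\mu)$, has non-negative entries, and fixes constants. Writing $Qf(u)=\sum_vQ(u,v)f(v)$, let $G_y$ be the graph with weights $\mu(u)Q(u,v)$. It has the same degrees as $G$. Its Laplacian is $I-Q$, with eigenvalues $\lambda_a/(y+\lambda_a)$.

Cuts of $G_y$ can be rounded to cuts of $G$ by an estimate in the spirit of \cite{KLLOT}.

\begin{lemma}\label{lem:scale}
If $\rho_{G_y}(k)\le1/32$, then $\rho_G(k)\le80\sqrt y\,\rho_{G_y}(k)$.
\end{lemma}

\begin{proof}
Let $S$ be one of $k$ disjoint sets attaining $\rho_{G_y}(k)$. Put $h=Q\1_S$, and let $b=\langle\1_S,\1_S-h\rangle$ be the weight of the boundary of $S$ in $G_y$. From $Lh=y(\1_S-h)$ we get
$$
\En(h)+y\|h-\1_S\|^2=yb.
$$
For $t\in[\frac12,\frac34]$, let $T_t=\{v:h(v)>t\}$. Then $\mu(S\setminus T_t)\le16\|h-\1_S\|^2\le16b\le\mu(S)/2$.

If an edge $\{u,v\}$ leaves some $T_t$, then $t$ lies between $h(u)$ and $h(v)$, and so
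$$
\tfrac14\le|t-\1_S(u)|\le|h(u)-h(v)|+|h(u)-\1_S(u)|.
$$
Multiplying by $4w(u,v)|h(u)-h(v)|$ and summing over these edges,
$$
\int_{1/2}^{3/4}\partial T_t\,dt\le4\,\En(h)+4\sqrt{\En(h)}\,\|h-\1_S\|\le4(y+\sqrt y)\,b\le10\sqrt y\,b.
$$
Hence some $T_t$ has $\phi(T_t)\le80\sqrt y\,b/\mu(S)$. The $k$ functions $h$ are non-negative and sum to at most $1$, so the $k$ sets obtained in this way are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $y=\lambda_\ell$ and $H=H_{k,\ell}$, and suppose first that $y>60\,C_0H$. Then $\lambda_k\le H<y$. The number $N$ of eigenvalues of $G_y$ below $1/2$ equals the number of eigenvalues of $G$ below $y$, so $k\le N<\ell$.

Let $0<\tau\le1/60$ with $\tau<\rho_{G_y}(k)$. Theorem \ref{thm:unit}, applied to $G_y$, gives
$$
\tau\sum_{a=k}^N\frac y{\lambda_a}\le\tau\sum_{a=k}^N\frac{y+\lambda_a}{\lambda_a}\le C_0(N-k+1).
$$
For $N<a\le\ell$ we have $\lambda_a=y$, so each of these indices adds $\tau\le C_0$ to the sum on the left. It follows that $\tau\le C_0H/y$. Since $C_0H/y<1/60$, we conclude that $\rho_{G_y}(k)\le C_0H/y$. Lemma \ref{lem:scale} now gives $\rho_G(k)\le80\,C_0H/\sqrt y$. This proves \eqref{eq:main}, and also \eqref{eq:general} in this case.

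If $y\le60\,C_0H$, then $\sqrt{\lambda_k}\le\sqrt H\lesssim H/\sqrt y$, and \eqref{eq:general} follows from \eqref{eq:li}.
\end{proof}

\subsection{Spiders and noisy hypercubes}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Note that $\Theta^2\le\xi_0\le1$. For $0\le j\le J$, put
$$
n_j=\lceil\Theta/\xi_j\rceil,\qquad d_j=1/\max\{\Theta,\xi_j\}\ge1.
$$
Considering the cases $\xi_j\le\Theta$ and $\xi_j>\Theta$ separately shows that $1/\xi_j\le n_jd_j\le2/\xi_j$ and $n_j\le2d_j$.

The graph has a center $o$. For each $j$ it has a \emph{leg}, which is a path of $n_j$ unit edges starting at $o$, with a loop at the far end that makes the degree there $d_j$. Without $o$, the leg has measure at most $d_j+2n_j\le5d_j$. We also attach $J$ leaves to $o$ by unit edges, so that there will be at least $k+2J$ vertices. We give $o$ a loop heavy enough that $\phi(\{o\})\le\xi_0$. Finally, we add $k-2$ isolated vertices with loops.

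\medskip\noindent
{\bf Expansion.} Among any $k$ disjoint non-empty sets, one avoids $o$ and the isolated vertices. Each leg or leaf that it meets contributes at least $1$ to its boundary and at most $5/\Theta$ to its measure. So $\rho_G(k)\ge\Theta/5$.

\medskip\noindent
{\bf Upper bounds on eigenvalues.} The function that grows linearly along leg $j$, and vanishes at $o$ and elsewhere, has Rayleigh quotient at most $1/(n_jd_j)\le\xi_j$. Apply Lemma \ref{lem:disjoint} to these functions for $j\le i$, together with the indicators of $o$ and of the isolated vertices. This gives $\lambda_{k+i}\le2\xi_i$.

\medskip\noindent
{\bf Lower bounds on eigenvalues.} Require functions to vanish at $o$ and at the isolated vertices. These are $k-1$ constraints, and they decouple the legs and leaves. Each leaf has eigenvalue $1$. On leg $j$ we have $\max f^2\le n_j\En(f)$, so all its eigenvalues are at least $1/(5n_jd_j)\ge\xi_j/10$. Thus only the legs $j<i$ have eigenvalues below $\xi_i/10$.

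One further constraint, at the far end of leg $j$, leaves the eigenvalues $1-\cos(\pi p/n_j)\ge2p^2/n_j^2$ for $1\le p<n_j$. There are none if $n_j=1$. Otherwise $n_j\le2\Theta/\xi_j$, and at most $n_j\sqrt{\xi_i/20}\le\Theta\sqrt{\xi_i}/(2\xi_j)$ of them lie below $\xi_i/10$. By the definition of $\Theta$, the total over $j<i$ is at most $\lfloor(i+1)/2\rfloor\le i$. By interlacing, $G$ has at most $(k-1)+i+i$ eigenvalues below $\xi_i/10$, as required.
\end{proof}

To see that \eqref{eq:general} needs its logarithm, fix $3\le k\le\ell$ and put $\zeta=\log2/\log k$. Consider the noisy hypercube on $\{0,1\}^\ell$, with weights $w(u,v)=\zeta^{\|u-v\|_1}$. It has $\lambda_2=\cdots=\lambda_{\ell+1}=2\zeta/(1+\zeta)$, and hypercontractivity gives $\phi(S)\ge1-(|S|/2^\ell)^\zeta$ for every $S$; see \cite[Section 4.4]{LOT}. Hence $\rho_G(k)\ge1/2$, whereas $H_{k,\ell}/\sqrt{\lambda_\ell}=\sqrt{\lambda_k}\lesssim1/\sqrt{\log k}$.

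\section{Conclusion}

Corollary \ref{cor:theta} and Theorem \ref{thm:lower} identify $\Theta_G(k)$ as the optimal spectral bound on $\rho_G(k)$, in the sense described in the introduction, whenever $\Theta_G(k)\le\sqrt{\lambda_k}/C$. For bounded $k$, the same holds with no restriction on the spectrum. We leave two questions open.

First, when $\Theta_G(k)\asymp\sqrt{\lambda_k}$, the best bound for a given spectrum lies between $\Omega(\sqrt{\lambda_k})$ and $O(\sqrt{\lambda_k\log k})$. We have not determined how the spectrum decides the correct order within this range.

Second, our proof is existential, because the cores come from an exact optimization. We do not know whether a simple procedure on the spectral embedding, such as a sweep or $k$-means, attains the bound \eqref{eq:main}.

\begin{thebibliography}{KLLOT13}

\bibitem[AG13]{AG}
L. Avena and A. Gaudilli\`ere. Random spanning forests, Markov matrix spectra and well distributed points. arXiv:1310.1723, 2013.

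\bibitem[Alo86]{Alo86}
N. Alon. Eigenvalues and expanders. \emph{Combinatorica}, 6:83--96, 1986.

\bibitem[AM85]{AM85}
N. Alon and V. D. Milman. $\lambda_1$, isoperimetric inequalities for graphs, and superconcentrators. \emph{J. Combin. Theory Ser. B}, 38:73--88, 1985.

\bibitem[Cha82]{Cha}
S. Chaiken. A combinatorial proof of the all minors matrix tree theorem. \emph{SIAM J. Algebraic Discrete Methods}, 3:319--329, 1982.

\bibitem[CZ21]{CZ}
F. Chung and J. Zeng. Forest formulas of discrete Green's functions. arXiv:2109.01324, 2021.

\bibitem[FH74]{FH}
J. Faraut and K. Harzallah. Distances hilbertiennes invariantes sur un espace homog\`ene. \emph{Ann. Inst. Fourier}, 24(3):171--217, 1974.

\bibitem[KKW12]{KKW}
A. Kassel, R. Kenyon, and W. Wu. Random two-component spanning forests. arXiv:1203.4858, 2012.

\bibitem[KLL17]{KLL}
T. C. Kwok, L. C. Lau, and Y. T. Lee. Improved Cheeger's inequality and analysis of local graph partitioning using vertex expansion and expansion profile. \emph{SIAM J. Comput.}, 46(3), 2017.

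\bibitem[KLLOT13]{KLLOT}
T. C. Kwok, L. C. Lau, Y. T. Lee, S. Oveis Gharan, and L. Trevisan. Improved Cheeger's inequality: analysis of spectral partitioning algorithms through higher order spectral gap. In \emph{STOC}, 2013. arXiv:1301.5584.

\bibitem[Li26]{Li}
Y. Li. A sharp higher-order Cheeger inequality. arXiv:2609.35369, 2026.

\bibitem[LOT14]{LOT}
J. R. Lee, S. Oveis Gharan, and L. Trevisan. Multi-way spectral partitioning and higher-order Cheeger inequalities. \emph{J. ACM}, 61(6), 2014. arXiv:1111.1055.

\bibitem[LRTV12]{LRTV}
A. Louis, P. Raghavendra, P. Tetali, and S. Vempala. Many sparse cuts via higher eigenvalues. In \emph{STOC}, 2012.

\bibitem[MP03]{MP}
R. R. Mettu and C. G. Plaxton. The online median problem. \emph{SIAM J. Comput.}, 32(3):816--832, 2003.

\bibitem[OT14]{OT}
S. Oveis Gharan and L. Trevisan. Partitioning into expanders. In \emph{SODA}, 2014.

\end{thebibliography}

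\end{document}
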